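\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{The numerical control of Lipschitz equisingularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a complex analytic set is trivialized along a submanifold by Lipschitz vector fields if and only if finitely many integers are constant on the submanifold. For families of isolated complete intersection singularities, of any dimension, the integers can be taken to be invariants of the members of the family.
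\end{abstract}

\section{Introduction}

In \cite{G2}, Gaffney proved that his infinitesimal Lipschitz condition $iL_A$ is generic, and used a multiplicity to find points where it holds in a family of hyperplane sections. His model was the theory of the Whitney conditions, where genericity is the first step and the final results are numerical. A family of isolated hypersurface singularities is Whitney equisingular if and only if the sequence $\mu^*$ is constant \cite{T1,BS2}, and there is a similar theorem for isolated complete intersection singularities (ICIS) \cite{G1}. For an arbitrary equidimensional set, the Whitney conditions along a submanifold amount to the equimultiplicity of the polar varieties \cite{T3}. In this paper we prove the counterparts of these theorems for Lipschitz equisingularity.

We call $X$ \emph{Lipschitz equisingular} along a submanifold $Y$ if the holomorphic vector fields on $Y$ extend locally to Lipschitz vector fields tangent to $X$. This holds along the strata of Mostowski's stratifications \cite{M}, and it is the notion of strong bi-Lipschitz triviality considered in \cite{FR,GS2}. Integrating the fields gives an ambient bi-Lipschitz trivialization.

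Our invariants count critical points on a space of configurations. For points $p_0,\dots,p_N$ of $\C^n$, consider the multivalued function
\begin{equation}\label{master}
\Phi_N=\prod_{0\le i<j\le N}\ \prod_{a=1}^n \ell_{ija}(p_j-p_i)^{\alpha_{ija}},
\end{equation}
where the $\ell_{ija}$ are generic linear forms and the exponents are generic. If $f$ defines an ICIS, put $p_0=0$ and let $p_1,\dots,p_N$ move on a Milnor fiber of $f$. We let $\nu_N(f)$ be the number of critical points of $\log\Phi_N$ which tend to the origin as the Milnor fiber tends to $f^{-1}(0)$. It is an upper semicontinuous analytic invariant. Our main result, Theorem \ref{icis}, is the following.

\smallskip
\emph{A family $f_t$ of ICIS of dimension $d\ge1$ is Lipschitz equisingular if and only if $\nu_N(f_t)$ is independent of $t$ for $1\le N\le 2^{2d+1}$.}
\smallskip

For a hypersurface, $\nu_1=\sum_i\binom ni\mu^{(i)}$, so the first of these invariants controls the Whitney conditions. The others measure exactly what must be added to them.

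For an arbitrary analytic set $X$, we let $p_1,\dots,p_N$ move on the smooth part of $X$, and take for $p_0$ a generic point of the ambient space tending to $x\in X$. The same count gives integers $\rho_N(X,x)$, and Theorem \ref{general} says:

\smallskip
\emph{$X$ is Lipschitz equisingular along a submanifold $Y$ of codimension $d$ in $X$ if and only if $\rho_N(X,y)$ is locally constant on $Y$ for $1\le N\le 2^{2d+1}$.}
\smallskip

The earlier criteria that we know of pass through Zariski equisingularity, and concern curves and surfaces. For plane curves, Lipschitz and Zariski equisingularity agree \cite{PT}. For surfaces in $\C^3$, generic Zariski equisingularity was characterized numerically by Brian\c con and Henry in the isolated case \cite{BH}, and by Parusi\'nski and P\u aunescu in general \cite{PP2}. It implies Lipschitz equisingularity \cite{PP1}, and the converse for normal surfaces is given in the preprint of Neumann and Pichon \cite{NP}. In higher dimension, Gaffney and da Silva proved that $iL_A$ is generic and necessary \cite{GS1,GS2}. Our proofs do not use Zariski equisingularity or the existence of Lipschitz stratifications.

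In section 2 we show that a logarithmic polar variety detects the failure of a Lipschitz estimate. Here we adapt the proof of Teissier's idealistic Bertini theorem \cite{T2}, as Gaffney did, and combine it with a dimension count of the kind familiar from conormal geometry. Counting the critical points of a generic product of powers is an idea from the study of arrangements and of the maximum likelihood degree; see \cite{H}, and \cite{TW,MH} for families.

In section 3 we define conditions $L_N$, which ask for a Lipschitz lifting at $N$ points at a time. The finiteness principle for Lipschitz selections of Brudnyi and Shvartsman \cite{BrS} shows that one of them is equivalent to Lipschitz equisingularity. We then construct the invariants.

In section 4 we prove the two criteria and apply them to hyperplane sections. We also show by an example that the condition $iL_{m_Y}$, whose genericity was left open in \cite{G2}, is not generic.

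All our results concern trivializations by vector fields. They show that the invariants are constant along a stratum of a Lipschitz stratification. We do not prove that, conversely, $Y$ can be completed to a Lipschitz stratification when they are constant. The bound $2^{2d+1}$ is not meant to be sharp.

\section{The theory of logarithmic polar varieties}

Analytic sets are reduced, and ``almost every'' refers to Lebesgue measure. We often impose at once countably many conditions which hold almost everywhere. For the standard facts on fiber dimension and on the local degree of a finite map, see \cite{Ch}.

\medskip
\noindent\emph{Setup.} A \emph{marked family} consists of:
\begin{enumerate}
\item an analytic set $Z$ with a holomorphic map $s:Z\to S$, where $S$ is open in $\C^k$;
\item an open subset $Z^{\sm}$, with analytic complement, on which $Z$ is smooth and $s$ is a submersion;
\item finitely many holomorphic maps $u_e:Z\to\C^{n_e}$, called \emph{edges}, which together with $s$ give an immersion of $Z^{\sm}$.
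\end{enumerate}
We write $Z_{s_0}$ for the fiber over $s_0$, and $Z^*$ for the part of $Z^{\sm}$ where no edge is zero.

\begin{definition}
A point $x_0\in Z$ is \emph{tame} if there is a constant $C$ such that, for all $x\in Z^*$ near $x_0$, each $\delta\in\C^k$ has a lift $v\in T_xZ$ with
$$|du_e(v)|\le C|\delta|\,|u_e(x)|\quad\text{for all }e.$$
\end{definition}

Tameness is an open condition. By the Hahn--Banach theorem, applied to the seminorm $\max_e|du_e(v)|/|u_e(x)|$, the lifts exist at $x$ if and only if, for covectors $\xi_e$ and $\tau$,
\begin{equation}\label{dual}
\sum_e\xi_e\,du_e=\tau\,ds\ \text{ on }T_xZ\quad\Longrightarrow\quad|\tau|\le C\sum_e|\xi_e|\,|u_e(x)|.
\end{equation}

A \emph{frame} is an element $\ell$ of $G=\prod_e GL(n_e,\C)$. Let $A$ index the rows $\ell_a$ of all these matrices, let $e(a)$ be the edge to which $a$ belongs, and put $w_a=\ell_a(u_{e(a)})$. Let $Z^\ell$ be the part of $Z^{\sm}$ where no $w_a$ is zero. We call a point \emph{$\ell$-tame} if it is tame when the scalar functions $w_a$ are taken as the edges. For $\alpha\in\C^A$ put
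$$\omega_{\ell,\alpha}=\sum_{a\in A}\alpha_a\frac{dw_a}{w_a}.$$
A \emph{weight} is a point $\lambda=(\ell,\alpha)$ of the connected manifold
$$\Omega=G\times\{\alpha:\operatorname{Re}\alpha_a>0\text{ for all }a\}.$$

\begin{definition}
Let $\Gamma^\circ_\lambda$ be the set of $x\in Z^\ell$ at which $\omega_\lambda$ vanishes on the tangent space of the fiber. Its closure $\Gamma_\lambda=\Gamma_\lambda(Z)$ is the \emph{polar variety} of weight $\lambda$.
\end{definition}

The set $\Gamma^\circ_\lambda$ is a difference of analytic sets, so $\Gamma_\lambda$ is analytic. Locally $\Gamma^\circ_\lambda$ is given by as many equations as the dimension of the fiber, so $\Gamma_\lambda$ has dimension at least $k$ at each of its points.

We shall also need the space
$$\cC^\circ=\{(x,\ell,\alpha,\tau): x\in Z^\ell,\ \omega_{\ell,\alpha}=\tau\,ds\text{ on }T_xZ\},$$
in which $\alpha\in\C^A$ is arbitrary and $\tau$ is determined by the other entries. The $dw_a$ span the cotangent spaces of the fibers, so $\cC^\circ$ is a vector bundle over the set of pairs $(x,\ell)$. Its part $\cC^\circ_\ell$ over a fixed frame is a manifold of pure dimension $|A|+k$. Let $\cC$ and $\cC_\ell$ be the closures of $\cC^\circ$ and $\cC^\circ_\ell$; they are analytic. By \eqref{dual} and homogeneity in $(\alpha,\tau)$,
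\begin{equation}\label{bad}
x\text{ is not $\ell$-tame}\iff(x,\ell,0,\tau)\in\cC_\ell\text{ for some }\tau\ne0.
\end{equation}
Differentiating $w_a=\ell_a(u_{e(a)})$ gives an identity of forms on $\cC^\circ$:
\begin{equation}\label{star}
\sum_a\alpha_a\frac{dw_a}{w_a}=\tau\,ds+\sum_a\alpha_a\frac{(d\ell_a)(u_{e(a)})}{w_a}.
\end{equation}
We evaluate this identity on wings, in the sense of Whitney.

\begin{lem}\label{wing}
Let $W$ be an analytic set, $W^\circ$ a dense open subset with analytic complement, and $B\subset W$ a locally closed submanifold. Every nonempty open subset of $B$ contains a nonempty open set $P$ for which there are a disc $\Delta$ and a holomorphic map $\gamma:P\times\Delta\to W$ with $\gamma(b,0)=b$ and $\gamma(b,r)\in W^\circ$ for $r\ne0$.
\end{lem}

\begin{proof}
If the open subset meets $W^\circ$, take $\gamma$ independent of $r$. Otherwise, work locally and take a resolution of $W$ on which the preimages of $B$ and of $W\setminus W^\circ$ are normal crossing divisors. Some component of the first maps submersively to $B$ at a point which lies on no other component of the second. Take a local section through this point and move it transversally off the divisor.
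\end{proof}

On a wing in $\cC$ or $\cC_\ell$, each $w_a$ is a power of $r$ times a unit. Hence, \emph{if $\alpha=0$ on $B$, the left side of \eqref{star}, applied to a holomorphic vector field $\partial$ with $\partial r=0$, tends to zero with $r$.}

\begin{lem}\label{bertini}
Fix $s_0\in S$. For almost every $\ell$, a point of $Z_{s_0}$ is tame if and only if it is $\ell$-tame.
\end{lem}

\begin{proof}
For almost every $\ell$ the set $Z^\ell$ is dense in $Z^*$. The lifts given by $\ell$-tameness satisfy the inequalities for tameness on $Z^\ell$, and we obtain lifts on $Z^*$ by passing to the limit.

For the converse, write $\cC\cap\{\alpha=0,\ s=s_0,\ \tau\ne0\}$ as a countable union of manifolds. By Sard's theorem, almost every $\ell$ is a regular value for the projections of all of them to $G$. Take such an $\ell$, and let $x\in Z_{s_0}$ fail to be $\ell$-tame. By \eqref{bad}, some point $(x,\ell,0,\tau)$ lies on a submanifold $B$ of this set which projects isomorphically onto an open subset of $G$.

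Take a wing along $B$, and use the entries of the frame together with $r$ as coordinates on it. Apply \eqref{star} to the derivative $\partial$ with respect to one entry of the row $\ell_a$. As $r\to0$ the left side tends to zero. So does $\tau\,\partial s$, because $s$ is constant on $B$. Hence $\alpha_au_{e(a)}/w_a\to0$ for every $a$. The covectors
$$\xi_e=\sum_{e(a)=e}\alpha_a\ell_a/w_a$$
therefore satisfy the equation in \eqref{dual} and $|\xi_e|\,|u_e|\to0$, while $\tau$ has a nonzero limit. So a dense set of points of $B$ lie over points which are not tame. As tameness is open, $x$ is not tame.
\end{proof}

\begin{lem}\label{residue}
Fix $s_0\in S$.

1) If some edge vanishes at $x_0\in Z_{s_0}$, then for every weight $\lambda$ the point $x_0$ is not in the closure of $\Gamma^\circ_\lambda\cap Z_{s_0}$.

2) For almost every $\lambda$, no $w_a$ vanishes at a tame point of $\Gamma_\lambda\cap Z_{s_0}$. In particular, such a point is in $\Gamma^\circ_\lambda$ if it is in $Z^{\sm}$.
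\end{lem}

\begin{proof}
Let $\phi$ be a holomorphic curve germ in $Z$ whose generic point lies in $\Gamma^\circ_\lambda$. The residue of $\phi^*\omega_\lambda$ is $\sum_a\alpha_a\operatorname{ord}(w_a\circ\phi)$. Its real part is positive if some $w_a$ vanishes at $\phi(0)$. On the other hand $\phi^*\omega_\lambda=\tau\,d(s\circ\phi)$. This form is zero if $\phi$ lies in a fiber, and it has no pole if $\phi(0)$ is $\ell$-tame, since $\tau$ is then bounded. Both claims follow by curve selection, using Lemma \ref{bertini} for the second.
\end{proof}

So the polar variety avoids a tame point at which an edge vanishes. The next result is the converse.

\begin{theorem}\label{polar}
Suppose that $x_0\in Z_{s_0}$ is not tame, and that all other points of $Z_{s_0}$ near $x_0$ are tame. Then $x_0\in\Gamma_\lambda$ for almost every $\lambda$.
\end{theorem}

\begin{proof}
Fix $\ell$ as in Lemma \ref{bertini}, and put $B=\cC_\ell\cap\{\alpha=0\}$. By \eqref{bad}, $B$ contains a point $b_0=(x_0,\ell,0,\tau_0)$ with $\tau_0\ne0$, and $b_0$ is isolated in its fiber under $(s,\tau):B\to T^*S$. So this map is finite at $b_0$.

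Apply \eqref{star}, with $\ell$ fixed, to wings in $\cC_\ell$ along the smooth part of $B$. We find that $\tau\,ds=0$ there. Thus each component of $B$ at $b_0$ is mapped by a generic immersion to an isotropic subset of $T^*S$, and so $\dim_{b_0}B\le k$.

Choose a map germ $\psi:(\cC_\ell,b_0)\to(\C^k,0)$ such that $b_0$ is isolated in $B\cap\psi^{-1}(0)$. Then $(\alpha,\psi):\cC_\ell\to\C^A\times\C^k$ is finite at $b_0$. Source and target have the same dimension, so it is onto a neighborhood of $0$. The image of $\cC_\ell\setminus\cC_\ell^\circ$ lies in a hypersurface $h(\alpha,\psi)=0$. For $\alpha$ outside a proper algebraic cone, $h(\epsilon\alpha,\psi)$ is not identically zero as a function of $(\epsilon,\psi)\in\C\times\C^k$. For such an $\alpha$ there are points of $\cC_\ell^\circ$ tending to $b_0$ whose exponent vectors are nonzero multiples of $\alpha$. They lie over $\Gamma^\circ_{\ell,\alpha}$, so $x_0\in\Gamma_{\ell,\alpha}$. The set of weights with this property is a Borel set, and Fubini's theorem finishes the proof.
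\end{proof}

\section{The $L_N$ conditions and the definition of the invariants}

\noindent\emph{Setup.} Let $(X,0)$ be an analytic germ in $\C^n\times\C^k$, with coordinates $(z,t)$, containing $Y=0\times\C^k$. Let $X_{\reg}$ be its smooth part, and put $d=\dim X-k$.

\begin{definition}
The pair $(X,Y)$ is \emph{Lipschitz equisingular} at $0$ if every germ of a holomorphic vector field on $Y$ extends to a Lipschitz vector field on a neighborhood of $0$ in $\C^{n+k}$ which is tangent to $X_{\reg}$.
\end{definition}

\begin{definition}
The pair satisfies $L_N$ at $0$ if there is a constant $C$ with the following property. For any set of at most $N$ points $q_i=(p_i,t_i)\in X_{\reg}$ near $0$, there are linear maps $V_i:\C^k\to\C^n$, with graphs in $T_{q_i}X$, such that
$$\|V_i\|\le C|p_i|,\qquad\|V_i-V_j\|\le C|q_i-q_j|.$$
\end{definition}

Thus $L_1$ is Verdier's condition W. The next lemma gives a form of $L_N$ which is invariant under holomorphic changes of coordinates, and so makes sense for any submanifold $Y\subset X$.

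\begin{lem}\label{anchor}
$L_N$ is equivalent to the existence of a constant $C$ with the following property. For $q_0\in Y$, a unit vector $v_0\in T_{q_0}Y$, and at most $N$ points $q_i\in X_{\reg}$, all points being near $0$, there are $v_i\in T_{q_i}X$ with
$$|v_i-v_j|\le C|q_i-q_j|\quad\text{for all }i,j\ge0.$$
\end{lem}

\begin{proof}
If $L_N$ holds and $v_0=(0,\delta)$, take $v_i=(V_i\delta,\delta)$.

Conversely, take the complete graph on $0,1,\dots,N$, with lengths $l_{0i}=|p_i|$ and $l_{ij}=|q_i-q_j|$ for $i,j\ge1$. Choose a spanning tree of least total length. Every edge of the path from $i$ to $j$ in this tree has length at most $l_{ij}$. Removing the vertex $0$ leaves subtrees, each with exactly one vertex $i$ adjacent to $0$. Apply the hypothesis to the points of each subtree, with $q_0=(0,t_i)$ and $v_0=(0,\delta)$. Adding along paths gives $|v_i-v_j|\le NCl_{ij}$ for all $i,j\ge 0$.

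Doing this for $\delta$ in a basis of $\C^k$, we obtain linear maps $(P_i,Q_i):\C^k\to T_{q_i}X\subset\C^n\times\C^k$ with
$$\|P_i\|+\|Q_i-I\|\le C'|p_i|,\qquad\|P_i-P_j\|+\|Q_i-Q_j\|\le C'|q_i-q_j|.$$
The maps $V_i=P_iQ_i^{-1}$ are as required.
\end{proof}

We use the following form of the finiteness principle; see \cite{BrS}, and the introduction of \cite{PR} for this statement.

\begin{theorem}[Brudnyi--Shvartsman]\label{finite}
Assign to each point $q$ of a metric space an affine subspace $E(q)\subset\mathbb R^m$ of dimension at most $h$. Suppose that, on every subset of at most $2^{h+1}$ points, $E$ has a selection whose Lipschitz constant is bounded independently of the subset. Then $E$ has a Lipschitz selection.
\end{theorem}

\begin{prop}\label{LN}
If $(X,Y)$ is Lipschitz equisingular, then $L_N$ holds for all $N$. Conversely, $L_N$ for $N=2^{2d+1}$ implies Lipschitz equisingularity.
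\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{anchor}, on extending the coordinate fields of $Y$. For the second, fix $\delta\in\C^k$. Put $E(q)=\{0\}$ for $q\in Y$, and
$$E(q)=\{v\in\C^n:(v,\delta)\in T_qX\}\quad\text{for }q\in X_{\reg}\setminus Y.$$
By $L_1$ the projection $T_qX\to\C^k$ is onto, so $E(q)$ is an affine space of real dimension at most $2d$. By $L_N$ the hypothesis of Theorem \ref{finite} holds near $0$. Take a Lipschitz selection for each $\delta$ in a basis, and extend it to a Lipschitz map on the ambient space. We get a Lipschitz family of linear maps $V(q):\C^k\to\C^n$, zero on $Y$, with graph in $T_qX$ for $q\in X_{\reg}$. A field $\eta(t)$ on $Y$ extends to $(V\eta,\eta)$.
\end{proof}

The flows of the fields $(V\delta,\delta)$ are bi-Lipschitz and preserve $Y$. They also preserve each irreducible component $X'$ of $X$. Indeed, the trajectories through $X'\setminus X_{\reg}$ sweep out a set of Hausdorff dimension at most $2\dim X'-1$. So a dense set of points of $X'$ have trajectories which stay in $X'\cap X_{\reg}$. Composing the flows for a real basis of $\C^k$ gives an ambient bi-Lipschitz homeomorphism over $Y$, fixing $Y$, which carries $X_0\times Y$ to $X$.

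\medskip
We now construct the invariants, in a setting which covers both of our criteria.

\medskip
\noindent\emph{Setup.} Let $\cX$ be a closed analytic subset of a neighborhood of $0\times S$ in $\C^n\times S$. We do not assume that it contains $0\times S$. Let $\cX^{\sm}$ be the set where $\cX$ is smooth and submersive over $S$. Let $\cX^N$ be the marked family
$$\{(p_1,\dots,p_N,s):(p_i,s)\in\cX\},$$
with edges $p_j-p_i$ for $0\le i<j\le N$, where $p_0=0$. Its distinguished open set is given by $(p_i,s)\in\cX^{\sm}$ for all $i$. On it $\omega_\lambda=d\log\Phi_N$, with $\Phi_N$ as in \eqref{master}. When we restrict $\cX$ to a submanifold $T\subset S$, we keep $\cX^{\sm}|_T$ as the distinguished open set.

\begin{definition}
The family $\cX$ satisfies the relative condition $R_N$ at $s_0$ if $(0,s_0)$ is tame in $\cX^{1},\dots,\cX^N$.
\end{definition}

Explicitly, at any set of at most $N$ nonzero points $p_i$ of \emph{one} fiber of $\cX^{\sm}$, near $(0,s_0)$, each $\delta$ has lifts $(v_i,\delta)$ with $|v_i|\le C|\delta|\,|p_i|$ and $|v_i-v_j|\le C|\delta|\,|p_i-p_j|$.

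For a family of hypersurfaces $F(z,t)=0$ as in \cite{G2}, $R_2$ implies $iL_A$. Indeed, for $\delta=\partial/\partial t_j$ it writes $(F_{t_j}(p_1),F_{t_j}(p_2))$ as a combination, with bounded coefficients, of generators of the double of $J_z(F)$.

Call $(z,s_0)\in\cX$ a \emph{trivial point} if near it there is a biholomorphism of $\C^n\times S$ over $S$, equal to the identity over $s_0$, which carries $\cX$ to $\cX_{s_0}\times S$. Near a trivial point the coordinate fields of $S$ have holomorphic lifts tangent to $\cX$.

We shall check tameness at a configuration by grouping the points which coincide there. An edge joining different groups does not vanish, so bounded lifts satisfy its inequality. Thus the groups can be treated separately. For a group at a nonzero trivial point we use the holomorphic lifts.

For a nonempty $J\subset\{1,\dots,N\}$, let $\cX^J$ be the marked family of configurations $p_J=(p_j)_{j\in J}$. Its edges are those edges $p_j-p_i$ of $\cX^N$ which have an index in $J$, with the points not indexed by $J$ set equal to $0$. A weight for $\cX^N$ induces a weight for $\cX^J$.

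\begin{lem}\label{limit}
Fix $s_0$. For almost every $\lambda$ the following holds. Suppose that $(p,s_0)\in\Gamma_\lambda(\cX^N)$, that $J=\{j:p_j\ne0\}$ is nonempty, and that $(p_j,s_0)$ is trivial for all $j\in J$. Then $(p_J,s_0)\in\Gamma^\circ_\lambda(\cX^J)$.
\end{lem}

\begin{proof}
Fix $J$, with complement $I$. Let $Z'$ be the marked family with points $(p_J,p_I,s)$, where $(p_j,s)\in\cX$ for $j\in J$ and $p_I\in(\C^n)^I$ is free. Its parameters are $(p_I,s)$, and its edges are those with an index in $J$. A critical point for $\cX^N$ is also critical for variations of $p_J$ alone. So $(p_J,0,s_0)\in\Gamma_\lambda(Z')$. This point is tame, by grouping. By Lemma \ref{residue}, applied to the fiber of $Z'$ over $(0,s_0)$, no $w_a$ of $Z'$ vanishes there.

The form $\omega_\lambda$ of $\cX^J$ therefore has a value at $p_J$. This value is a limit of covectors conormal to nearby fibers. By triviality it lies in the conormal space of $(\cX_{s_0})^J$, that is, in the closure of the conormal bundle of the smooth part. Let $\Xi$ be the part of this space over the singular locus; its dimension is less than $n|J|$. The map
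$$(p_J,\lambda)\mapsto\omega_\lambda(p_J)\in T^*(\C^n)^J$$
is a submersion where it is defined, so the preimage of $\Xi$ has dimension less than $\dim\Omega$. For almost every $\lambda$, then, $p_J$ must be a smooth point of $(\cX_{s_0})^J$, and the lemma follows.
\end{proof}

Let $\cK$ be the closure in $\cX^N\times\Omega$ of $\cK^\circ=\{(x,\lambda):x\in\Gamma^\circ_\lambda\}$. As $\cK^\circ$ is isomorphic to an open part of $\cC^\circ$, it is a manifold of pure dimension $\dim S+\dim\Omega$. The fibers of $\cK\to\Omega$ have dimension at least $\dim S$ everywhere, while almost every fiber of $\cK\setminus\cK^\circ$ has smaller dimension. So the fiber of $\cK$ over almost every $\lambda$ is $\Gamma_\lambda$.

Let $\deg(s,\lambda)$ be the local degree of $\cK\to S\times\Omega$ at $(0,s,\lambda)$. It is $0$ if this point is not on $\cK$, and $\infty$ if the map is not finite there. Put
$$m_N(s)=\min_{\lambda\in\Omega}\deg(s,\lambda).$$

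\begin{prop}\label{degree}
Suppose that all points $(z,s_0)\in\cX$ with $z\ne0$ small are trivial. Then on a neighborhood of $s_0$:

1) $m_N(s)$ is finite, and equals $\deg(s,\lambda)$ for almost every $\lambda$.

2) The sets $\{s:m_N(s)\ge j\}$ are analytic, and $m_N(s)\le m_N(s_0)$.

3) Suppose $s_h\to s$, where $0\notin\cX_{s_h}$ and all points of $\cX_{s_h}$ are trivial. Then, for almost every $\lambda$, $m_N(s)$ is the number of points of $\Gamma^\circ_\lambda$ over $s_h$ in a sufficiently small neighborhood of $p=0$, for $h$ large.
\end{prop}

\begin{proof}
Take $\lambda$ generic. If $(0,s_0)$ were a limit of other points of $\Gamma_\lambda$ over $s_0$, we could choose them all with the same set $J$. Lemma \ref{limit} would then contradict Lemma \ref{residue}(1) for $\cX^J$. So $\deg(s_0,\lambda)$ is finite, and hence so is $\deg(s,\lambda)$ for $s$ near $s_0$.

For fixed $s$, the weights with $\deg(s,\lambda)=\infty$ form a proper analytic subset of $\Omega$, by semicontinuity of fiber dimension. On its connected complement the sets $\{\deg\ge j\}$ are analytic. This proves 1).

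Choose $\lambda_0$ with $\deg(s_0,\lambda_0)=m_N(s_0)$, and a small neighborhood $S'\times\Omega'$ of $(s_0,\lambda_0)$. There $\deg(s,\lambda)\le m_N(s_0)$. By 1), the set $\{m_N\ge j\}\cap S'$ is the intersection, over $\lambda\in\Omega'$, of the analytic sets $\{s:\deg(s,\lambda)\ge j\}$. This proves 2).

For almost every $\lambda$, Lemma \ref{limit} shows that all points of $\cK$ over $(s_h,\lambda)$ are in $\cK^\circ$. By Sard's theorem, applied to the part of $\cK^\circ$ over $s_h$, they are nondegenerate critical points. So $\cK\to S\times\Omega$ is a local isomorphism at each of them, which gives 3).
\end{proof}

\begin{definition}\label{inv}
1) Let $X$ be an analytic subset of an open set $S\subset\C^n$. We define $\rho_N(X,x)$ to be $m_N(x)$ for the family of translates $\{(z,x):x+z\in X\}$.

2) Let $f:(\C^n,0)\to(\C^r,0)$ define an ICIS of dimension $n-r\ge1$. We define $\nu_N(f)$ to be $m_N(0)$ for the family $\{(z,c):f(z)=c\}$.
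\end{definition}

In the first family every point is trivial, and in the second every point where $f$ is a submersion is trivial. So the invariants are finite, and Proposition \ref{degree}(3) gives the descriptions in the introduction.

\begin{prop}\label{nu1}
For an isolated hypersurface singularity, $\nu_1(f)=\sum_{i=0}^n\binom ni\mu^{(i)}(f)$, where $\mu^{(i)}$ is the Milnor number of a generic $i$-dimensional section and $\mu^{(0)}=1$.
\end{prop}

\begin{proof}
The $w_a$ are generic linear coordinates. The map $g=(w_a\,\partial f/\partial w_a)_a$ is finite. By additivity of intersection multiplicities, its degree is the sum of the Milnor numbers of the restrictions of $f$ to the coordinate subspaces, which is the stated number. The polar curve is $g^{-1}(\C\alpha)$. Write $g=\sigma\alpha$ on it; for generic $\alpha$ the function $\sigma$ has degree $\deg g$. On each branch $df=\sigma\omega_\lambda$, and $\omega_\lambda$ has a simple pole. So $f$ and $\sigma$ have the same order on each branch, and $f$ also has degree $\deg g$ on the polar curve.
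\end{proof}

\section{The numerical criteria}

We first relate the numbers $m_N$ to the conditions $R_N$.

\begin{theorem}\label{key}
Suppose that all points $(z,0)\in\cX$ with $z\ne0$ small are trivial. Let $T\subset S$ be a submanifold through $0$.

1) If $m_1,\dots,m_N$ are constant on $T$ near $0$, then $\cX|_T$ satisfies $R_N$ at $0$.

2) The converse holds if all points $(z,t)\in\cX$ near $0$, with $z\ne0$ and $t\in T$, are trivial.
\end{theorem}

\begin{proof}
For almost every $\lambda$, a small neighborhood of $(0,0,\lambda)$ in $\cK$ is a branched cover of degree $m_N(0)$ of a neighborhood of $(0,\lambda)$ in $S\times\Omega$. The local degrees at the points of any fiber add up to $m_N(0)$.

1) For $t\in T$ near $0$ we have $\deg(t,\lambda)\ge m_N(t)=m_N(0)$. So the fiber of the cover over $(t,\lambda)$ has no point other than $p=0$. Thus, for almost every $\lambda$,
\begin{equation}\label{nosplit}
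\Gamma_\lambda(\cX^N)\cap\{s\in T\}\subset\{p=0\}\quad\text{near the origin}.
\end{equation}
As $\Gamma^\circ_\lambda$ does not meet $p=0$, the polar variety of $(\cX|_T)^N$ is empty near the origin.

By induction we may assume $R_{N-1}$, the condition $R_0$ being empty. Let $p\ne0$ be a point of the special fiber of $(\cX|_T)^N$ near $0$. At most $N-1$ of the $p_i$ are zero, and we use $R_{N-1}$ for this group. The other groups lie at trivial points. So $p$ is tame. By Theorem \ref{polar}, the origin is tame too.

2) Suppose that $R_N$ holds but $m_N$ is not constant; the argument for smaller indices is the same. There are $t_h\to0$ in $T$ with $m_N(t_h)<m_N(0)$. Choose $\lambda$ generic for $0$ and for all the $t_h$. Since $\deg(t_h,\lambda)=m_N(t_h)$, there are points $(p^h,t_h)\in\Gamma_\lambda$ with $p^h\ne0$ and $p^h\to0$. We may assume that the set $J$ of nonzero entries of $p^h$ is independent of $h$. By Lemma \ref{limit}, $(p^h_J,t_h)\in\Gamma^\circ_\lambda(\cX^J|_T)$, so the origin lies on $\Gamma_\lambda(\cX^J|_T)$. But the origin is tame in $\cX^J|_T$, by $R_N$, and the edges vanish there. This contradicts Lemma \ref{residue}(2).
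\end{proof}

\begin{theorem}\label{general}
Let $X$ be an analytic subset of an open set of $\C^n$, let $Y\subset X$ be a submanifold, and let $y\in Y$. Put $d=\dim_yX-\dim_yY$.

1) $(X,Y)$ satisfies $L_N$ at $y$ if and only if $\rho_1(X,\cdot),\dots,\rho_N(X,\cdot)$ are constant on $Y$ near $y$.

2) $(X,Y)$ is Lipschitz equisingular at $y$ if and only if $\rho_N(X,\cdot)$ is constant on $Y$ near $y$ for $1\le N\le2^{2d+1}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{key} to the family of translates, with $T=Y$. A vector $(v,\delta)$ is tangent to this family at a smooth point $(z,x)$ exactly when $v+\delta\in T_{x+z}X$. So $R_N$ for its restriction to $Y$ is the condition of Lemma \ref{anchor}. This gives 1), and 2) follows from Proposition \ref{LN}.
\end{proof}

With Proposition \ref{degree}(2), this shows that $L_N$ and Lipschitz equisingularity each hold exactly off a nowhere dense analytic subset of $Y$. In particular we recover Mostowski's theorem that $X$ is generically bi-Lipschitz trivial along $Y$.

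To use invariants of the fibers, we must pass from $R_N$, which compares points of one fiber, to $L_N$, which compares points of different fibers. We do this by deforming the total space to a product.

\begin{prop}\label{joint}
In the first setup of section 3, suppose that $X\setminus Y$ is smooth and submersive over $Y$. Then $(X,Y)$ satisfies $L_N$ at $0$ if and only if the family $X\to Y$ satisfies $R_N$ at $0$.
\end{prop}

\begin{proof}
Clearly $L_N$ implies $R_N$. Assume $R_N$ and, by induction, $L_{N-1}$.

Consider the marked family $W$ with parameters $(t,\kappa)\in\C^k\times\C$, whose points are the configurations $(p_i,\theta_i)\in\C^n\times\C^k$, $1\le i\le N$, such that
$$\theta_1=0,\qquad q_i:=(p_i,t+\kappa\theta_i)\in X.$$
We work near $0$. The set $W^{\sm}$ is given by $p_i\ne0$ for all $i$. The edges are the $p_i$ and the differences $(p_j-p_i,\theta_j-\theta_i)$.

If the linear maps $V_i$ have graphs in $T_{q_i}X$, then a vector $(\delta,\epsilon)\in\C^k\times\C$ has the lift
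$$\dot\theta_i=0,\qquad\dot p_i=V_i(\delta+\epsilon\theta_i).$$
At a point of $W$, group the indices for which $(p_i,\theta_i)$ coincide. The point is tame if, for each group, the $q_i$ of nearby configurations admit maps $V_i$ as in the definition of $L_N$. This is automatic for a group with $p_i\ne0$. We obtain three facts.
\begin{enumerate}
\item[(a)] The nonzero points of the fiber over $(0,0)$ are tame near $0$. Indeed, since $\theta_1=0$, a group with $p_i=0$ has at most $N-1$ members, and $L_{N-1}$ applies.
\item[(b)] If $(X,Y)$ satisfies $L_N$ at $(0,t)$, all points of the fiber over $(t,0)$ are tame.
\item[(c)] The origin is tame in the restriction $W'$ of $W$ to $\kappa=0$. Here all the $q_i$ lie in one fiber, and $R_N$ applies.
\end{enumerate}

We claim that the origin is tame in $W$. Suppose not. By Theorem \ref{general}, there are $t_h\to0$ such that $L_N$ holds at $(0,t_h)$. Choose $\lambda$ generic for the fibers over $(0,0)$ and over all $(t_h,0)$. By (a) and Theorem \ref{polar}, $0\in\Gamma_\lambda(W)$. By (a) and Lemma \ref{residue}(2), the other points of $\Gamma_\lambda(W)$ over $(0,0)$ near $0$ lie in $\Gamma^\circ_\lambda$. By Lemma \ref{residue}(1), they do not accumulate at $0$. So $\Gamma_\lambda(W)\to\C^k\times\C$ is finite at $0$.

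Since $\Gamma_\lambda(W)$ has dimension at least $k+1$, this map is onto a neighborhood of $0$. Hence there are points $x_h\to0$ of $\Gamma_\lambda(W)$ over $(t_h,0)$. By (b) and Lemma \ref{residue}(2), they lie in $\Gamma^\circ_\lambda(W)$, and so in $\Gamma^\circ_\lambda(W')$. Then $0\in\Gamma_\lambda(W')$, which contradicts (c) and Lemma \ref{residue}(2). The claim is proved.

By openness, the point $p=\theta=t=0$ is tame for some fixed $\kappa\ne0$. Given $N$ distinct points $q_i=(p_i,t_i)$ of $X\setminus Y$ near $0$, put $t=t_1$ and $\theta_i=(t_i-t_1)/\kappa$. Lift the vectors $(\delta,0)$, for $\delta$ in a basis of $\C^k$, and put $P_i\delta=\dot p_i$ and $Q_i\delta=\delta+\kappa\dot\theta_i$. Then $(P_i,Q_i)$ maps $\C^k$ into $T_{q_i}X$, and
$$Q_1=I,\quad\|P_i\|\le C|p_i|,\quad\|P_i-P_j\|+\|Q_i-Q_j\|\le C|q_i-q_j|.$$
The maps $V_i=P_iQ_i^{-1}$ satisfy the inequalities of $L_N$. If some of the given points lie on $Y$, take $V_i=0$ there and use $L_{N-1}$ for the others.
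\end{proof}

\begin{theorem}\label{icis}
Let $F:(\C^n\times\C^k,0)\to(\C^r,0)$ be holomorphic with $F(0,t)=0$, and suppose that $f_0$ defines an ICIS of dimension $d=n-r\ge1$, where $f_t=F(\cdot,t)$. Put $X=F^{-1}(0)$ and $Y=0\times\C^k$. Then the sets $\{t:\nu_N(f_t)\ge j\}$ are analytic, and the following are equivalent.

1) $(X,Y)$ is Lipschitz equisingular at $0$.

2) $\nu_N(f_t)$ is constant near $0$ for $1\le N\le2^{2d+1}$.

3) $\nu_N(f_t)$ is constant near $0$ for every $N$.

\noindent More precisely, $\nu_1,\dots,\nu_N$ are constant if and only if $d_zF$ has rank $r$ on $X\setminus Y$ and $L_N$ holds.
\end{theorem}

\begin{proof}
Let $\cX=\{(z,t,c):F(z,t)=c\}$, with parameters $(t,c)$, and let $T=\{c=0\}$. Then $\cX|_T=X$, and the points where $d_zF$ has rank $r$ are trivial. Fix $t$, and take nonzero regular values $c_h\to0$ of $f_t$. The count in Proposition \ref{degree}(3) along $(t,c_h)$ involves only $f_t$. So $m_N(t,0)=\nu_N(f_t)$, and the first claim follows from Proposition \ref{degree}(2).

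Let $\Sigma$ be the set where $d_zF$ has rank less than $r$. It is finite over the space of parameters $(t,c)$, because $f_0$ defines an ICIS. By Sard's theorem, $\dim\Sigma<k+r$.

We show that $\Sigma\cap X\subset Y$ near $0$ if $\nu_1$ is constant. Otherwise there are points $(z_h,t_h)\to0$ of $\Sigma\cap X$ with $z_h\ne0$. Choose $\lambda$ so that \eqref{nosplit} holds for $N=1$ and no $w_a$ vanishes at any $z_h$. Consider the locus in $\C^n\times\C^k$ where the $(r+1)\times n$ matrix formed by $d_zF$ and $\omega_\lambda$ has rank at most $r$. It contains $(z_h,t_h)$, and has dimension at least $k+r$ there. Off $\Sigma$ it is $\Gamma^\circ_\lambda(\cX^1)$. So $(z_h,t_h,0)\in\Gamma_\lambda(\cX^1)$, contrary to \eqref{nosplit}.

The last claim of the theorem now follows from Theorem \ref{key} and Proposition \ref{joint}. With Proposition \ref{LN}, it shows that 2) implies 1). Clearly 3) implies 2).

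Assume 1). The trivialization shows that $X_t\setminus\{0\}$ is locally bi-Lipschitz homeomorphic to the manifold $X_0\setminus\{0\}$. By Sampaio's theorem \cite{S}, a complex analytic germ which is bi-Lipschitz homeomorphic to a smooth germ is smooth. The ideal of $f_t$ is reduced, since it defines a complete intersection of positive dimension with isolated singularities. So $d_zF$ has rank $r$ on $X\setminus Y$. All the $L_N$ hold by Proposition \ref{LN}, and 3) follows from the last claim.
\end{proof}

For $N=1$ and $r=1$, the last claim and Proposition \ref{nu1} give back the theorem of Teissier and Brian\c con--Speder, since each $\mu^{(i)}$ is upper semicontinuous. Write $\nu^*=(\nu_1,\dots,\nu_{2^{2d+1}})$.

\begin{cor}\label{strata}
1) $\nu_N(f)$ depends only on the germ $f^{-1}(0)\subset(\C^n,0)$, up to biholomorphism of $(\C^n,0)$.

2) For a family of ICIS with a section, the level sets of $\nu^*$ partition the base into locally closed analytic sets. The family induced by a holomorphic map from a connected manifold is Lipschitz equisingular at every point if and only if the map has its image in one level set.
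\end{cor}

\begin{proof}
For 1), we must compare $f$ with $M\cdot(f\circ\phi)$, where $\phi$ is a biholomorphism germ and $M$ an invertible matrix of functions. The germs $\phi_t=(1-t)\mathrm{id}+t\phi$ and $M_t=(1-t)I+tM$ are invertible for all but finitely many $t\in\C$. Over the connected set of these $t$, the family $M_t\cdot(f\circ\phi_t)$ is locally analytically trivial. So $\nu_N$ is constant on it. Part 2) is a restatement of Theorem \ref{icis}.
\end{proof}

Applied to a versal deformation with section, 2) gives the Lipschitz analogue of the $\mu^*$-constant stratum. We next return to hyperplane sections. In \cite{G2} the minimality of a multiplicity was shown to be sufficient for $iL_A$. We now have a necessary and sufficient condition for Lipschitz equisingularity itself.

\begin{cor}
Let $(X,0)\subset(\C^n,0)$ be an ICIS of dimension at least $2$. Let $U$ be the set of hyperplanes $H$ through $0$ whose linear equation defines, together with the equations of $X$, an ICIS. The family of sections $X\cap H$ is Lipschitz equisingular at $H_0\in U$ if and only if each entry of $\nu^*(X\cap H)$ attains at $H_0$ its minimum on $U$.
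\end{cor}

\begin{proof}
The set $U$ is Zariski open, hence connected. By semicontinuity, $\nu_N$ is constant near $H_0$ exactly when it is minimal there. Apply Theorem \ref{icis}.
\end{proof}

We end with two examples. The first shows that $\nu_2$ carries information which $\mu^*$ does not.

\begin{exa}
The family $F=z^3+tx^4z+y^6+x^6$ of Brian\c con and Speder \cite{BS1} has constant $\mu^*$, hence constant $\nu_1$. Put $t=-3\sigma^2$, fix $\zeta$ with $\zeta^6=-1$, and consider the two points
$$p_\pm=(\sigma,y_\pm,\pm\sigma^3),\qquad y_\pm=\zeta\sigma(1\mp2\sigma^3)^{1/6},$$
of $X_t$. At both, $F_z=0$. A lift of $\partial/\partial t$ at $p_\pm$, with $x$- and $y$-components $a_\pm$ and $b_\pm$, must satisfy
$$a_\pm-\frac{\sigma}{y_\pm}\,b_\pm=\mp\frac{\sigma^2}{6(1\mp2\sigma^3)}.$$
The two right sides differ by a term of order $\sigma^2$. Since $p_+-p_-=O(\sigma^3)$, condition $R_2$ would make the left sides differ by $O(\sigma^3)$. So $R_2$ fails, and $\nu_2(f_0)>\nu_2(f_t)$ for generic small $t$.
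\end{exa}

The second shows why the other condition of \cite{G2} could not have served in place of $R_2$. Recall that $iL_{m_Y}$ asks that the double $(F_t)_D$ be integrally dependent on the double of $m_YJ_z(F)$, on $X\times_YX$.

\begin{exa}
Let $F=(w^2-x^3)(w^2-tx^3)$. For $t\ne0,1$ this is an equisingular family of plane curves, so it is Lipschitz equisingular. Fix such a $t$, and consider the curves
$$p=(\sigma^2,\sigma^3),\qquad p'=(\sigma^2/t,\sigma^3/t)$$
in the $(x,w)$-plane, which lie on the two branches of $X_t$. On both of them $w/x=\sigma$ and $F_x/F_w=-3\sigma/2$. Hence, for every $h\in m_YJ_z(F)$, the values of $h/(xF_w)$ at $p$ and $p'$ differ by $O(\sigma^2)$. But $F_t/(xF_w)$ is $0$ at $p$ and $-\sigma/(2t)$ at $p'$. By the curve criterion, $iL_{m_Y}$ fails at every $t\ne0,1$. So it is neither generic nor necessary for Lipschitz equisingularity.
\end{exa}

\end{document}
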